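\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\swapnumbers
\newtheorem{theorem}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cU}{\mathcal U}
\newcommand{\sH}{\mathsf H}\newcommand{\sS}{\mathsf S}\newcommand{\sE}{\mathsf E}
\newcommand{\sO}{\mathsf O}\newcommand{\sK}{\mathsf K}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}\newcommand{\p}{\mathfrak p}
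\newcommand{\fl}{\mathfrak l}\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Kos}{Kos}\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Hilbert modular varieties below the middle degree]{The cohomology of Hilbert modular varieties below the middle degree and algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of degree $g\geq3$ and let $\ell\geq5$ be unramified in $F$. We determine the mod $\ell$ cohomology of every congruence subgroup of $\SL_2(\cO_F)$ of level prime to $\ell$ in all degrees below $g$. Up to Euler classes, it is the cohomology of the \'etale homotopy model of Dwyer and Friedlander. This is an unstable Quillen--Lichtenbaum theorem for Hilbert modular groups. For principal congruence subgroups it expresses the $\Z_\ell$-homology through the derived symmetric powers of a $K_2$-group. The proof combines geometric Jacquet--Langlands relations with patching at the Eisenstein ideal.
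\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

The mod $\ell$ cohomology of a locally symmetric space is expected to have a non-degenerate part confined to a narrow band around the middle degree \cite[Conjecture B]{CG}. For Shimura varieties this is known in great generality at generic maximal ideals of the Hecke algebra \cite{CS,DvHKZ,YZ}. For Hilbert modular varieties, Caraiani and Tamiozzo \cite{CT} prove it whenever the residual Galois representation has non-solvable image. They also bound the degrees in which other non-Eisenstein eigensystems occur, as evidence for a mod $\ell$ form of Arthur's description of the degenerate cohomology.

These are vanishing theorems, and they leave open what the cohomology outside the middle degree is. We compute it below the middle degree for Hilbert modular varieties, without localising at any maximal ideal.

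Throughout, $F$ is a totally real field of degree $g\geq3$ with ring of integers $\cO$, and $\ell\geq5$ is a prime unramified in $F$. Let $\n\subset\cO$ be an ideal prime to $\ell$, and let $\Gamma\subset\SL_2(\cO)$ be the preimage of a subgroup $\bar\Gamma\subset\SL_2(\cO/\n)$. As $\Gamma$ has no $\ell$-torsion, its $\ell$-adic cohomology is that of the Hilbert modular variety $\Gamma\backslash\mathfrak H^g$. Each real place $\tau$ gives an Euler class $\omega_\tau\in H^2(\SL_2(F),\Z)$. In degrees below $g$, the square-free monomials $\omega_I=\prod_{\tau\in I}\omega_\tau$ form a basis of the rational cohomology \cite{Har}. Let $\Omega$ be the graded $\F_\ell$-vector space with basis the symbols $\omega_I$.

To a $\Z[1/\ell]$-algebra $R$, Dwyer and Friedlander \cite{DF1,DF2} attach a space $\cE(R)$ and a natural map $B\SL_2(R)\to\cE(R)$. The space $\cE(R)$ consists of the sections, over the \'etale homotopy type of $R$, of a fibration whose fibre is the $\ell$-completion of $B\mathrm{SU}(2)$. Its homotopy groups are computed by Galois cohomology. Taking the homotopy fibre product gives a map
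\[
B\Gamma\longrightarrow\cE(\Gamma):=\cE(\cO[1/\ell])\times_{\cE(\cO/\n)}B\bar\Gamma .
\]

\begin{theorem}\label{A} (see Theorem~\ref{main})
The map
\[
H^*(\cE(\Gamma),\F_\ell)\otimes\Omega\longrightarrow H^*(\Gamma,\F_\ell)
\]
is bijective in degrees $<g$ and injective in degree $g$.
\end{theorem}

For the principal congruence subgroup $\Gamma(\n)$, including $\SL_2(\cO)$ itself, this becomes a closed formula. Put $\sK(\n)=K_2(\cO,\n)\otimes\Z_\ell$, a finite group. Choose a free resolution $0\to P_1\to P_0\to\sK(\n)\to0$ over $\Z_\ell$. The derived symmetric power $L_a\Sym^m\sK(\n)$ is the $a$-th homology of the Koszul complex $\bigwedge^\bullet P_1\otimes\Sym^{m-\bullet}P_0$.

\begin{theorem}\label{B}
For every $i<g$,
\[
H_i(\Gamma(\n),\Z_\ell)\simeq\bigoplus_{2j+2m+a=i}\bigl(L_a\Sym^m\sK(\n)\bigr)^{\oplus\binom gj}.
\]
If $\kappa=\dim\sK(\n)/\ell$, then $\dim H^i(\Gamma(\n),\F_\ell)$ is the coefficient of $t^i$ in
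\[
(1+t^2)^g\Bigl(\frac{1+t^3}{1-t^2}\Bigr)^{\kappa}.
\]
\end{theorem}

\begin{rem}\leavevmode
\begin{enumerate}
\item By the Birch--Tate formula \cite{Wil}, the order of $K_2(\cO)\otimes\Z_\ell$ is the $\ell$-part of $\zeta_F(-1)$. Suppose for example that $\ell$ divides $\zeta_F(-1)$ exactly once. Then below degree $g$ the odd homology of $\SL_2(\cO)$ with $\Z_\ell$-coefficients vanishes, and
\[
H_{2n}(\SL_2(\cO),\Z_\ell)\simeq\Z_\ell^{\binom gn}\oplus(\Z/\ell)^{\sum_{j<n}\binom gj}.
\]
\item For $\SL_\infty$, the comparison with the \'etale model is the subject of the Quillen--Lichtenbaum conjecture, proved by Voevodsky and Rost; Calegari \cite{Cal} applies it to congruence subgroups. In fixed rank, Dwyer and Friedlander \cite{DF2} prove injectivity for certain special rings, and \cite{AR} surveys the problem. For $\SL_2$, degree one is Serre's congruence subgroup theorem \cite{Ser}, which we use, and Hutchinson \cite{Hut} computes $H_2$ after inverting sufficiently many primes. The link between $K_2$ and Eisenstein torsion is studied for Bianchi groups in \cite{CV}. Pan \cite{Pan} studies the rational completed cohomology of Hilbert modular varieties below the middle degree.
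\item Bijectivity fails in degree $g$, where cusp forms and Eisenstein series contribute. We do not treat $\ell\leq3$, primes ramified in $F$, or levels divisible by $\ell$.
\end{enumerate}
\end{rem}

\subsection{The method of proof}

We first show that $\SL_2(F_v)$, for $v\nmid\ell$, acts trivially on the cohomology below the middle degree. As in \cite{CT}, we use Artin vanishing on the Goren--Oort strata and their identification with quaternionic Shimura varieties by Tian and Xiao \cite{TX}. This determines the Hecke eigenvalues but gives no bound on the size of the cohomology. Finding that bound is the main problem.

By Ribet's method \cite{Rib}, a cusp form congruent to the constant function produces a class in a Selmer group of $\F_\ell(-1)$, which is dual to $K_2(\cO)/\ell$. When this group is non-zero we remove it by changing the local conditions. At suitable places $v$ of norm $1$ modulo $\ell^N$ we replace the condition ``inertia acts trivially'' by ``a chosen Frobenius lift acts trivially''. This is a non-abelian form of the transverse condition of Mazur and Rubin \cite{MR}.

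No level structure imposes this condition. However, the Hecke algebra at such a place is a group algebra, as in \cite{Ven}, and we impose it by a Koszul complex of Hecke operators on patched cohomology. The patching follows \cite{TW}, with ultrafilters as in \cite{Sch}.

For a definite quaternion algebra only the constant functions survive this operation. We carry the result over to Hilbert modular varieties by alternately restricting to Goren--Oort strata and uniformising at one place; there, only the $\omega_I$ survive. Finally, the operators in the Koszul complex are derivations of the patched cohomology ring. This forces the ring to be a divided power algebra, as it is for the \'etale model.

\subsection{Notation}

We write $k=\F_\ell$, $\A_f$ for the finite adeles of $F$, $\Gal_F$ for its absolute Galois group and $\epsilon$ for the $\ell$-adic cyclotomic character. The reduction $\bar\epsilon$ has order $\ell-1\geq4$ on the inertia group at each place $\fl\mid\ell$.

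A finite place $v$ has residue field $k_v$ of cardinality $q_v$. We put $G_v=\SL_2(F_v)$, and $K_v,K_v'$ denote adjacent maximal compact subgroups, with intersection $I_v$.

If $\cR$ is a complex of smooth representations, $\cR^K$ denotes its \emph{derived} invariants under $K$. The action of $G_v$ on its tree gives
\begin{equation}\label{tree}
\cR^{G_v}=\fib\bigl(\cR^{K_v}\oplus\cR^{K_v'}\to\cR^{I_v}\bigr).
\end{equation}

We fix an infinite set, of density zero, of odd primes $p\neq\ell$ which split completely in $F$ and satisfy $p^2\not\equiv1\pmod\ell$. These primes and the places above them are called \emph{auxiliary}. At an auxiliary place, compact subgroups have pro-order prime to $\ell$.

\section{Quaternionic Shimura varieties}

This section collects the two geometric relations between quaternionic Shimura varieties that we need.

\subsection{The towers}

Let $B$ be a quaternion algebra over $F$, with norm one group $B^1$. Let $\Sigma_B$ be its set of split real places and $d_B=|\Sigma_B|$. Put
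\[
Y_{B,K}=B^1(F)\backslash\mathfrak H^{\Sigma_B}\times B^1(\A_f)/K,\qquad\cR_B=\varinjlim_KR\Gamma(Y_{B,K},k).
\]
We view $\cR_B$ in the derived category of smooth representations of $B^1(\A_f)$. For $I\subset\Sigma_B$, the class $\omega_I$ is a morphism $k\to\cR_B[2|I|]$ in this category. Let $\Omega_B\subset\Omega$ be the span of these $\omega_I$. Up to sign, $\omega_\tau$ is the Chern class of the Hodge line bundle at $\tau$.

When two algebras are isomorphic at a set of places, we identify them there by whichever isomorphism the geometry provides. Our statements hold for every choice.

\subsection{Goren--Oort strata}\label{GO}

Let $p$ be an auxiliary prime above which $B$ splits, and fix hyperspecial level at $p$. An isomorphism $\C\simeq\bar\Q_p$ matches each real place $\tau$ with a place $\p_\tau\mid p$. The tower has a smooth integral model, which is proper unless $B=M_2(F)$. Let $\bar Y$ be its geometric special fibre. We use the following known facts.

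\subsubsection{}\label{GO1}
The partial Hasse invariants cut out smooth proper divisors $Z_\tau\subset\bar Y$, for $\tau\in\Sigma_B$, with normal crossings. For $J\subset\Sigma_B$ put $Z_J=\bigcap_{\tau\in J}Z_\tau$. Let $B_J$ be obtained from $B$ by ramifying at $\tau$ and $\p_\tau$ for all $\tau\in J$.

By \cite[Theorem 5.2]{TX}, restricted to geometric connected components, $Z_J$ is the special fibre of the smooth model for $B_J$ with maximal level at $p$. The identification is equivariant away from $p$. It comes from an isogeny which does not affect the $\p_\tau$-divisible group for $\tau\notin J$, so it preserves these $\omega_\tau$. For $\tau\in J$ the Hodge bundle on $Z_J$ is equivariantly torsion, of order dividing a power of $p^2-1$, so $\omega_\tau$ restricts to zero.

\subsubsection{}\label{GO2}
Let $j_J$ be the inclusion into $\bar Y$ of $Z_J\smallsetminus\bigcup_{\tau\notin J}Z_\tau$. Then
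\[
H^i(\bar Y,j_{J!}k)=0\qquad\text{for }i<d_B-|J|.
\]
This follows from Artin vanishing and duality. The stratum is smooth and affine, except for the ordinary locus of a Hilbert modular variety, which becomes affine when the cusps are added; see \cite[\S7.2]{CT}.

\subsubsection{}\label{GO3}
The $\p_\tau$-divisible group is equivalent to one of dimension one and height two. So the model $Y_0$ with Iwahori level at $\p_\tau$ has the Deligne--Rapoport structure. Its special fibre is the union of two smooth pieces which cross along $Z_\tau$, where $Y_0$ has equation $xy=p$. Each piece maps homeomorphically onto both hyperspecial models.

The complex $\Psi_\tau$ of nearby cycles has $\mathcal H^0=k$ and $\mathcal H^1=k_{Z_\tau}$. With Iwahori level at several places, the nearby cycles are the tensor product of the $\Psi_\tau$. They compute the cohomology of the generic fibre, also in the non-proper case \cite[Corollary 5.20]{LS}.

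\subsection{Uniformisation at one place}

The next result is a form of the \v Cerednik--Drinfeld theorem in which a single factor of the symmetric space is uniformised. The argument is that of \cite[Theorem 6.30]{RZ}; see \cite{vHS} for general relations of this kind.

\begin{prop}\label{CD}
Suppose that $B$ is split at an auxiliary place $w$ and ramified at a real place $\tau$. Let $B'$ be obtained by switching these two invariants, and put
\[
\cW=\fib\bigl(\cR_B^{I_w}/\cR_B^{K_w}\oplus\cR_B^{I_w}/\cR_B^{K'_w}\to\cR_B^{I_w}\bigr),
\]
where the two quotients are viewed as direct summands of $\cR_B^{I_w}$. There is an exact triangle, equivariant away from $w$,
\[
\cR_B^{G_w}\longrightarrow\cR_{B'}^{B'^1(F_w)}\longrightarrow\cW[-1].
\]
For $I\subset\Sigma_B$, the first map sends $\omega_I$ to $\omega_I$. The second sends $\omega_\tau\omega_I$ to a non-zero multiple of the image of $\omega_I$ under $\cR_B^{I_w}[-2]\to\cW[-1]$.
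\end{prop}

\begin{proof}
Choose a CM extension $E/F$ which splits $B$ and is inert at $w$. Write $B^1=\mathrm{SU}(V)$ and $B'^1=\mathrm{SU}(V')$, with Hermitian planes that are isomorphic away from $w$ and $\tau$. Choose $\C\simeq\bar\Q_p$ matching $\tau$ with $w$. Consider the $p$-adic completions of the two PEL moduli spaces, both of which are proper.

For $V$, the $w$-divisible group has signature $(2,0)$. It is rigid, and pro-\'etale locally isomorphic to a fixed group $\mathbb X$ with group of self-quasi-isogenies $\mathrm U(V_w)$. Trivialising it gives infinite level at $w$.

For $V'$, the $w$-divisible group has signature $(1,1)$ and a polarisation of degree $p^2$. Every such group over $\bar\F_p$ is isogenous to $\mathbb X$. By \cite[Theorem 1.2]{KR}, their Rapoport--Zink space is the formal model of Drinfeld's half-plane $\mathcal D$, equivariantly for $\mathrm{SU}(V_w)=G_w$.

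Take an abelian scheme $A$ for $V$ with $A[w^\infty]\simeq\mathbb X$, and a point $X\dashrightarrow\mathbb X$ of the Rapoport--Zink space. There is a unique abelian scheme $w$-isogenous to $A$ with $w$-divisible group $X$. This defines a $\mathrm U(V_w)$-torsor over the moduli space for $V'$, namely the torsor of quasi-isogenies to $\mathbb X$. The construction does not change the Tate modules away from $w$ or the Hodge bundles away from $\tau$. On a connected component of the generic fibre it gives
\[
Y_{B'}^{\mathrm{an}}\simeq(Y_B^{\mathrm{an}}\times\mathcal D)/G_w,
\]
with infinite level on the right, and infinite level away from $w$ on the left.

Cover $\mathcal D$ by the usual wide open sets indexed by the vertices of the tree. They meet in annuli indexed by the edges. Their groups $H^0$ contribute \eqref{tree}. Taking residues identifies $H^1$ of an annulus with $k$, and $H^1$ of a wide open set with the functions of sum zero on the adjacent edges. These contribute $\cW[-1]$, which gives the triangle.

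By Kodaira--Spencer, $2\omega_\tau$ is up to sign the equivariant canonical class of $\mathcal D$. It is a multiple of the generator of $H^2([\mathcal D/G_w],\Z_\ell)$ given by the annulus. On a Mumford curve with $n$ nodes, this generator has degree $n$ and the canonical class has degree $2n(p-1)/(p+1)$. The ratio is an $\ell$-adic unit.
\end{proof}

\section{The Hecke action below the middle degree}

The purpose of this section is to show that the local groups away from $\ell$ act trivially in low degrees. Fix a place $v$ of residue characteristic $p'\neq\ell$. Let $N\subset G_v$ be the upper unipotent group and $N_0\subset N$ a compact open subgroup. For a smooth representation $\pi$, put $\Phi\pi=\pi/\pi^{N_0}$. This functor is exact. As the conjugates of $N_0$ generate $G_v$, we have $\Phi\pi=0$ if and only if $G_v$ acts trivially.

\subsection{Euler classes and the Hodge--Tate period map}

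\begin{lem}\label{euler}
Let $B$ be split at $v$ and let $\tau\in\Sigma_B$. Then $\omega_\tau\colon\Phi\cR_B\to\Phi\cR_B[2]$ is zero in the derived category of smooth representations of $B^1(\A_f^{p'})$.
\end{lem}

\begin{proof}
Choose a PEL datum whose group $H$ has derived group $B^1$. By \cite[Theorem I]{DvHKZ}, the good reduction locus of its Shimura variety at infinite level is equivariantly a fibre product $\mathrm{Igs}\times_{\mathrm{Bun}_H}\mathscr F\ell$, and the second projection is $\pi_{\mathrm{HT}}$. This locus has the same cohomology as the Shimura variety \cite{LS}. We restrict to the part lying in one geometric connected component, which computes $\cR_B$.

We have $\mathscr F\ell=\prod_{\Sigma_B}\mathbb P^1$, and we choose $\C\simeq\bar\Q_{p'}$ so that $\tau$ induces $v$. Let $D\subset\mathscr F\ell$ be the divisor on which the $\tau$-coordinate is the fixed point of $N$. The Hodge bundle at $\tau$ is the pullback of $\cO(\pm D)$. So cup product with $\omega_\tau$ factors, equivariantly for $N\times B^1(\A_f^{p'})$, through restriction to $\pi_{\mathrm{HT}}^{-1}(D)$. It suffices to show that $N$ acts trivially on the cohomology of this space.

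Let $\tilde N\supset N$ be the group of upper unipotent automorphisms of the trivial bundle on the Fargues--Fontaine curve of $F_v$ with at most a simple pole at the point defined by $\tau$. It acts on the affine Grassmannian over $\mathrm{Bun}_H$. It preserves $D$, because the lattice $\langle t^{-1}e_1,e_2\rangle$ is fixed by upper unipotent matrices with a simple pole in $t$. So the action of $N$ on $\pi_{\mathrm{HT}}^{-1}(D)$ extends to $\tilde N$. Now $\tilde N=H^0(\cO(1))$ is a perfectoid open disc. It is connected and universally acyclic with $k$-coefficients, so its points act trivially on cohomology.
\end{proof}

\subsection{Triviality of the action}

\begin{prop}\label{triv}
Let $B$ be split at $v$, let $K\subset B^1(\A_f^v)$ be compact and let $i<d_B$. Then $G_v$ acts trivially on $H^i(\cR_B^K)$. The same holds with $\Z/\ell^n$-coefficients.
\end{prop}

\begin{proof}
By Hochschild--Serre and d\'evissage, it suffices to prove that $\Phi H^i(\cR_B)=0$ for $i<d=d_B$. We use induction on $d$. Every class is fixed by a hyperspecial subgroup at some auxiliary prime $p\neq p'$, so we place ourselves in the setting of \S\ref{GO}.

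Let $\cG_\tau$ be the cone on $\bar Y$ of the map from $k$ to the direct image of $\Psi_\tau$. If $j$ is the inclusion of the complement of $Z_\tau$, there is a triangle
\begin{equation}\label{Gtau}
j_!k\longrightarrow\cG_\tau\longrightarrow k_{Z_\tau}[-1].
\end{equation}
Put $\cG_J=\bigotimes_{\tau\in J}\cG_\tau$. Its cohomology is obtained from $\cR_B$ by applying the exact functor $\pi\mapsto\pi^{I_\p}/\pi^{K_\p}$ at $\p=\p_\tau$ for $\tau\in J$, and taking hyperspecial invariants at the other places above $p$.

We show by descending induction on $J$, for all choices of hyperspecial subgroups, that $\Phi H^i(\bar Y,\cG_J)=0$ for $i<d$. The case $J=\emptyset$ is the proposition. The case $J=\Sigma_B$ follows from \S\ref{GO2}, since $\cG_{\Sigma_B}$ is an iterated extension of the complexes $j_{J'!}k[-|J'|]$.

Let $\tau\notin J$ and $\p=\p_\tau$. The restriction of $\cG_J$ to $Z_\tau$ is an iterated extension of complexes $k_{Z_{J'\cup\tau}}[-|J'|]$ with $J'\subset J$. By \S\ref{GO1} and induction on $d$,
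\begin{equation}\label{lowZ}
\Phi H^{i-2}(Z_\tau,\cG_J)=0.
\end{equation}
With \eqref{Gtau} and the statement for $J\cup\tau$, this gives $\Phi H^i(\bar Y,j_!j^*\cG_J)=0$. It therefore suffices to show that every $x\in\Phi H^i(\bar Y,\cG_J)$ restricts to zero on $Z_\tau$.

Write $R\Gamma(\bar Y,\cG_J)=\cM^{K_\p}$, where $\cM$ is defined in the same way with no level at $\p$. By the statement for $J\cup\tau$, the groups $\Phi H^i$ of $\cM^{K_\p}$, $\cM^{K'_\p}$ and $\cM^{I_\p}$ coincide. So $x$ lifts to a class $\tilde x\in\Phi H^i(\cM^{G_\p})$.

By \eqref{tree}, $\cM^{G_\p}$ is computed by nearby cycles on the diagram $\mathcal Y=(Y\leftarrow Y_0\to Y')$ of integral models of these three levels. The sheaf $\mathcal H^1\Psi_\tau$ lives on the middle term, and gives an exact sequence
\[
H^i(\bar{\mathcal Y},\cG_J)\longrightarrow H^i(\cM^{G_\p})\xrightarrow{\ \mathrm{res}\ }H^{i-2}(Z_\tau,\cG_J).
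\]
By \eqref{lowZ}, $\tilde x$ comes from the first group. Hence $\mathrm{res}(\omega_\tau\tilde x)=\pm\mathrm{res}(\omega_\tau)\cdot x|_{Z_\tau}$.

The Hodge bundles of $Y$ and $Y'$ are glued over the generic fibre of $Y_0$ by the differential of the universal isogeny. This differential vanishes to order one along exactly one of the two pieces of the special fibre. Its Kummer class therefore generates $\mathcal H^1\Psi_\tau$, so $\mathrm{res}(\omega_\tau)$ is a unit. But $\omega_\tau\tilde x=0$ by Lemma~\ref{euler}. Thus $x|_{Z_\tau}=0$.
\end{proof}

\section{Transverse local conditions}

We now construct a functor $\sH^*$ which imposes transverse local conditions, and we evaluate it on definite quaternion algebras.

\subsection{Choice of the places}

Fix a unit $\theta\in\cO^\times$ which is not an $\ell$-th power. Let $Q$ be a finite set of places with $q_v\equiv1\pmod\ell$, each equipped with a Frobenius lift $\phi_v\in\Gal_{F_v}$. For $M=k$ or $k(-1)$, let $\Sel(M)\subset H^1(F,M)$ consist of the classes which are unramified outside $Q$ and vanish on every $\phi_v$. For $M=k(-1)$ such classes are locally trivial at $\ell$.

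At an auxiliary place, every class in $H^1(F_w,M)$ is unramified, because $q_w^2\not\equiv1\pmod\ell$.

\begin{lem}\label{primes}
For each $N\geq1$ there are a set $Q_N$, of size bounded independently of $N$, and lifts $\phi_v$, such that $\Sel(k)=\Sel(k(-1))=0$ and every $v\in Q_N$ splits completely in $L=F(\mu_{\ell^N},\theta^{1/\ell^N})$.
\end{lem}

\begin{proof}
Starting from $Q=\emptyset$, we add places one at a time, lowering the sum of the two dimensions at each step. Suppose that $0\neq c\in\Sel(M)$. By the Greenberg--Wiles formula, the dual Selmer group has dimension $\dim\Sel(M)$ if $M=k(-1)$, and $\dim\Sel(M)+g-1$ if $M=k$. So it contains a non-zero class $c^*$, which for $M=k$ we take not proportional to the Kummer class of $\theta$.

The group $H^1(\Gal(L/F),k(j))$ vanishes for $j=-1,2$. It is spanned by a class ramified at $\ell$ for $j=0$, and by the class of $\theta$ for $j=1$. So $c$ and $c^*$ restrict to non-zero homomorphisms on $\Gal_L$. A group is not the union of two proper subgroups, so Chebotarev gives a new place $v$, split in $L$, at which both classes are non-zero.

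By reciprocity against $c^*$, relaxing the condition at $v$ does not enlarge $\Sel(M)$. Imposing vanishing on any $\phi_v$ therefore lowers its dimension.

For the other module $M'$, consider the image of the relaxed Selmer group in the plane $H^1(F_v,M')$. If it is a line, choose $\phi_v$ on which this line does not vanish. If it is zero or the whole plane, choose any $\phi_v$. In each case $\dim\Sel(M')$ does not increase.
\end{proof}

Fix a non-principal ultrafilter $\cU$ on the integers $N$. We may assume that $|Q_N|=r$ is constant. We number each $Q_N$, and we use the letter $v$ also for the index.

\subsection{The functor $\sH^*$}\label{functor}

For $v\in Q_N$ and $m\leq N$, let $I_v(m)$ be the subgroup of the standard Iwahori subgroup whose diagonal entries are $\ell^m$-th powers modulo $v$. Let $\varpi_v$ be a uniformiser corresponding to $\phi_v$, and let $\delta_v\in\cO_v^\times$ lift a generator of $k_v^\times$.

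We write $U_v^{\pm1}$ for $q_v^{-1}$ times the Hecke operator of $\mathrm{diag}(\varpi_v,\varpi_v^{-1})^{\pm1}$. We write $\delta_v$ for the operator of $\mathrm{diag}(\delta_v,\delta_v^{-1})$, and $w_v$ for that of the Weyl element.

Take coefficients killed by $\ell^n$, with $m+n\leq N$. The linear terms in the quadratic relations of the Hecke algebra of $I_v(m)$ are divisible by $(q_v-1)/\ell^m$, so they vanish. The Hecke algebra is therefore the group algebra of $(\Z\times\Z/\ell^m)\rtimes\{\pm1\}$, with generators $U_v,\delta_v,w_v$. The elements
\[
y_v=\delta_v-\delta_v^{-1},\qquad z_v=U_v-U_v^{-1}
\]
anticommute with $w_v$. All these operators are compatible with increasing $m$.

For a module $M$ over these algebras and $J\subset Q_N$, let $M[J]$ be the summand on which $w_v=-1$ for $v\in J$ and $w_v=1$ for $v\notin J$. Let $\Kos(M)$ be the total complex of the cube $J\mapsto M[J]$ with maps $z_v$. It lies in degrees $0,\dots,r$. The cube with maps $y_v$ would impose the unramified condition; we have exchanged the roles of inertia and Frobenius.

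Let $\A'$ be the finite adeles at the non-auxiliary places. Let $K_N(m)\subset\SL_2(\A')$ be the product of the $I_v(m)$ for $v\in Q_N$ and of the $\SL_2(\cO_x)$ for $x\notin Q_N$. Let $T_x$ be the spherical operator of $\mathrm{diag}(\varpi_x,\varpi_x^{-1})$. The \emph{Eisenstein ideal} $\m$ is generated by $\ell$ and the $T_x-\deg T_x$, for non-auxiliary $x\notin Q_N$ prime to $\ell$. For a bounded below complex $\cR$ of smooth $k$-representations of $\SL_2(\A')$, put
\[
\sH^j(\cR)=\varinjlim_m\prod\nolimits_\cU H^j\bigl(\Kos(\cR^{K_N(m)})\bigr)_\m .
\]
Here $\prod_\cU$ is the ultraproduct over $N$. The invariants are taken on an injective resolution, so the Hecke operators act on the complex itself. The functor $\sH^*$ is cohomological, and if $\cR$ lies in degrees $\geq a$ then so does $\sH^*(\cR)$.

\subsection{Definite quaternion algebras}

\begin{prop}\label{definite}
Let $B$ be totally definite and split at all non-auxiliary finite places. Let $K$ be any compact open subgroup at the auxiliary places. Then $\sH^0(\cR_B^K)=k$ consists of the constants, and $\sH^j(\cR_B^K)=0$ for $j\neq0$.
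\end{prop}

The proof occupies the rest of this section.

\subsubsection{Step 1: two spaces of forms}

Choose a character $\eta$ of $(\cO/\ell^c)^\times$, for some $c\geq1$, of $\ell$-power order and with $\eta(\theta)\neq1$. Let $\sO=\Z_\ell[\eta]$, with uniformiser $\lambda$ and residue field $k$. Let $M_{N,m}$ be the $\m$-part of the space of $\sO$-valued functions on $B^1(F)\backslash B^1(\A_f)$, in one of two cases:
\begin{enumerate}
\item[(i)] the level is $KK_N(m)$;
\item[(ii)] the level at $\ell$ is changed to $\Gamma_0(\ell^c)$ with character $\eta$, and we take the ordinary part at all $\fl\mid\ell$.
\end{enumerate}
Finite subgroups of $B^1(F)$ have order prime to $\ell$, so $M_{N,m}$ is free over $\sO[(\Z/\ell^m)^r]$. Let $\T_N$ be the reduced local $\sO$-algebra generated by the $T_x$ acting on $M_{N,N}$, for $x$ as in the definition of $\m$.

An eigenform is either constant or the restriction of a form on $B^\times$ of parallel weight two. Its Galois representation $\rho$ \cite{Car,Tay} satisfies $\tr\ad^0\rho(\mathrm{Frob}_x)=(T_x+1)/q_x$; for the constants we take $\rho=\epsilon\oplus1$. As $\bar\epsilon^2\neq1$, there is a unique twist with $\det\rho=\epsilon$ and $\bar\rho^{\mathrm{ss}}=\bar\epsilon\oplus1$. We use this twist, and we also write $\rho$ for the product over all eigenforms.

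We have $\tr\rho(\sigma)\in\T_N$. If $\bar\epsilon(\sigma)\neq-1$ this follows from Hensel's lemma. The remaining case follows from the identity
\[
\tr\rho(\sigma)\tr\rho(\sigma')=\tr\rho(\sigma\sigma')+\epsilon(\sigma')\tr\rho(\sigma\sigma'^{-1})
\]
with $\bar\epsilon(\sigma')\neq\pm1$.

At $\fl\mid\ell$, the representation $\rho$ has a quotient character $\psi_\fl\equiv1$. On inertia, $\psi_\fl^2$ is trivial in case (i) and equals $\eta^{\pm1}$ in case (ii), the sign depending only on conventions. In case (ii) this follows from \cite{Hid}, since $\bar\epsilon^2$ is ramified.

In case (i), a twist of $\rho$ comes locally from an $\ell$-divisible group \cite{Ski}. By \cite{Ray}, its residual inertial characters are products of fundamental characters over two complementary sets. Their ratio is $\bar\epsilon^{\pm1}$, and for $\ell\geq5$ this forces one of the sets to be empty. So the group is ordinary, and the twist is unramified. By local-global compatibility \cite{Ski}, it also follows that $T_\fl+1$ is invertible on $M_{N,m}$ in case (i).

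\subsubsection{Step 2: the transverse ideal}

Diagonalise $\rho(\sigma_0)$ for some $\sigma_0$ with $\bar\epsilon(\sigma_0)\neq1$. Then
\[
\rho=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad
\mathcal A:=\T_N[\rho(\Gal_F)]=\begin{pmatrix}\T_N&\fb\\\fc&\T_N\end{pmatrix},
\]
with $a\equiv\bar\epsilon$, $d\equiv1$ and $\fb\fc$ contained in the maximal ideal. There is an injection $\Hom_{\T_N}(\fc,k)\to H^1(F,k(-1))$, sending $f$ to the class of $\bar\epsilon^{-1}\cdot(f\circ c)$ \cite[Theorem 1.5.5]{BC}.

These classes are locally trivial at $\fl\mid\ell$. Indeed, on the decomposition group we have
\[
\bigl(\rho(\sigma)-\epsilon\psi_\fl^{-1}(\sigma)\bigr)\bigl(\rho(\sigma')-\psi_\fl(\sigma')\bigr)=0.
\]
Taking $\bar\epsilon(\sigma')\neq1$ shows that the corresponding extension of $\bar\epsilon$ by $1$ contains a copy of $\bar\epsilon$.

For $\sigma\in\Gal_F$, put
\[
P(\sigma)=\epsilon(\sigma)^{-1}\rho(\sigma)^2-\epsilon(\sigma)\rho(\sigma)^{-2}
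=\frac{\tr\rho(\sigma)}{\epsilon(\sigma)}\begin{pmatrix}a-d&2b\\2c&d-a\end{pmatrix}(\sigma).
\]
Let $\fa_N\subset\T_N$ be the sum of $(\ell^N)$ and the $r$ ideals $\tr(P(\phi_v)\mathcal A)$.

\begin{lem}\label{ideal}
We have $y_v^2\in\fa_N+(\lambda)$ for all $v$. In case (ii) we also have $(\eta(\theta)-1)^{r+1}\in\fa_N$.
\end{lem}

\begin{proof}
As $\Sel(k(-1))=0$, the elements $c(\phi_v)$ generate $\fc$. Hence $\fb\fc\subset\fa_N$, and modulo $\fa_N$ the function $d$ is a character of $\ell$-power order. It equals $\psi_\fl$ at $\fl$. Since $\fa_N$ contains $a(\phi_v)-d(\phi_v)$ and $q_v-1$, it satisfies $d(\phi_v)=1$.

Modulo $\fa_N+(\lambda)$, the character $d$ is unramified at $\ell$, so it is trivial because $\Sel(k)=0$. Let $\iota_v$ be an inertia element corresponding to $\delta_v$. By local-global compatibility $y_v^2=\tr\rho(\iota_v^4)-2$, which gives the first claim.

We have $\tr\rho(\iota_v^{\ell^N})=2$, so $(d(\iota_v)^{\ell^N}-1)^2\in\fa_N$. The unit $\theta$ is an $\ell^N$-th power at each $v\in Q_N$. Global reciprocity, applied to $d^2$ and $\theta$, expresses $\eta(\theta)^{\pm1}$ modulo $\fa_N$ as a product of $r$ elements $1+x$ with $x^2=0$. This gives the second claim.
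\end{proof}

\subsubsection{Step 3: patching}

Put
\[
M=\varinjlim_{m,n}\prod\nolimits_\cU M_{N,m}\otimes\ell^{-n}\sO/\sO .
\]
The term indexed by $(m,n)$ is free over the finite Gorenstein ring $\sO/\ell^n[(\Z/\ell^m)^r]$, and it is the submodule of $M$ killed by the corresponding ideal. So $M$ is an injective module over $\sO[[y_1,\dots,y_r]]$. Each $M[J]$ is then injective over $S=\sO[[y_1^2,\dots,y_r^2]]$. The $\lambda$-torsion $\bar M\subset M$ has the same properties over $k$. We do not claim any finiteness for these modules.

\begin{lem}\label{homotopy}
The ideal $\prod_\cU\fa_N$ kills the cohomology of $\Kos(M)$ and of $\Kos(\bar M)$.
\end{lem}

\begin{proof}
The sequence $(\ell^N)$ acts as zero. Fix $v$ and a sequence of elements $X\in\mathcal A$, and put
\[
\alpha=\tr(P(\iota_v)X),\qquad\beta=\tr(P(\phi_v)X).
\]
We claim that $y_v(\alpha z_v-\beta y_v)=0$ on $M_{N,N}$. This can be checked in characteristic zero, on eigenvectors with $y_v\neq0$. Such a vector generates a regular principal series at $v$. There $\rho$ is a sum of two characters whose ratio takes the values $U_v$ at $\phi_v$ and $\delta_v$ at $\iota_v$. So $P(\iota_v)=\mathrm{diag}(y_v,-y_v)$ and $P(\phi_v)=\mathrm{diag}(z_v,-z_v)$, which proves the claim. As $y_v$ is surjective on $M$, we get $\alpha z_v=\beta y_v$ on $M$.

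Let $M^\pm$ be the eigenspaces of $w_v$. An element of $M^+$ killed by $y_v$ is represented by functions invariant under $\SL_2(\cO_v)$. These lift to invariant functions in characteristic zero, for which $\rho(\iota_v)=1$. So such an element is killed by $\alpha$.

Since $y_v\colon M^+\to M^-$ is onto, we may define $h\colon M^-\to M^+$ by $h(y_vf)=\alpha f$. The relation $\alpha z_v=\beta y_v$ gives $z_vh=\beta$ on $M^-$, and $hz_v=\beta$ on $M^+=y_vM^-$. The map $h$ commutes with the operators at the other places of $Q_N$, so it gives a null-homotopy of $\beta$ on $\Kos(M)$. The same argument applies to $\bar M$.
\end{proof}

In case (ii), the two lemmas show that a power of the maximal ideal $\m_S$ kills the cohomology of $\Kos(M)$. Suppose that $H^j$ is its highest non-zero cohomology group. As $S$ is regular of dimension $r+1$,
\[
\Ext_S^{j+r+1}(k,\Kos(M))=H^j/\m_SH^j\neq0 .
\]
This is impossible for a complex of injectives in degrees $0,\dots,r$. So $\Kos(M)$ is acyclic. Since $M$ is divisible, $\Kos(\bar M)$ is acyclic too.

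In case (i), we apply the same argument to $\Kos(\bar M)$ over the $r$-dimensional ring $S/\lambda$. It shows that the cohomology, which is $\sH^*(\cR_B^K)$, is concentrated in degree zero.

\subsubsection{Step 4: stabilisation at $\ell$}

Let $f$ be a $k$-valued function invariant under $K_\fl$, and let $U_\fl$ be the unnormalised Iwahori operator of $\mathrm{diag}(\ell,\ell^{-1})$. On the tree one sees that
\[
U_\fl f=(T_\fl+1)f-f',
\]
where $f'$ is the $K'_\fl$-invariant function obtained by summing $f$ over neighbours. In characteristic $\ell$, the operator $U_\fl$ kills $K'_\fl$-invariant functions, so $U_\fl^2f=U_\fl(T_\fl+1)f$.

Suppose that $f$ lies in the part where $T_\fl+1$ is invertible. Then $U_\fl f$ is ordinary. If $U_\fl f=0$, then $(T_\fl+1)f$ is $G_\fl$-invariant, hence constant by strong approximation, and so $f$ is constant. No non-zero constant is ordinary.

Applying this at each $\fl$ in turn, we see that $\prod_\fl U_\fl$ maps the module $\bar M$ of case (i) to that of case (ii), with kernel the constants. This map commutes with the $z_v$ and $w_v$. Since $H^0(\Kos(\bar M))=0$ in case (ii), the group $\sH^0(\cR_B^K)$ consists of the constants. This proves Proposition~\ref{definite}. \qed

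\section{From definite algebras to Hilbert modular varieties}

In this section we transport Proposition~\ref{definite} to $M_2(F)$.

\subsection{Induction on the ramification}

A \emph{datum} $(B,T,K)$ consists of a quaternion algebra $B$ split at all non-auxiliary finite places, a finite set $T$ of auxiliary places at which $B$ splits, and a compact open subgroup $K=\prod K_w$ at the remaining auxiliary places, maximal where $B$ ramifies. Its \emph{excess} is $d_B$ minus the number of finite ramified places. With $G_T=\prod_{w\in T}G_w$, the Euler classes define a map
\begin{equation}\label{om}
\Omega_B^n\longrightarrow\sH^n(B,T):=\sH^n(\cR_B^{G_T\times K}).
\end{equation}

\begin{prop}\label{transport}
There is a constant $c$ such that, for every datum with $|T|\geq c$, the map \eqref{om} is bijective for $n<g$ and injective for $n=g$.
\end{prop}

\begin{proof}
Let $B,B',w$ be as in Proposition~\ref{CD}, with $w\notin T$. The algebras $B$ and $B'$ have the same excess. Suppose that \eqref{om} is bijective in degrees $<n$ for $(B,T)$ with each of the levels $K_w,K'_w,I_w$. Then $\sH^j(\cW^{G_T\times K})=\Omega_B^{j-1}$ for $j<n$, and the classes $\omega_\tau\omega_I$ map onto these groups. We obtain an exact sequence
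\[
0\to\sH^n(B,T\cup w)\to\sH^n(B',T)\to\Omega_B^{n-2}\to0 .
\]
Under this assumption, therefore:
\begin{itemize}
\item[$(*)$] the map \eqref{om} is bijective in degree $n$ for $(B,T\cup w)$ if and only if it is so for $(B',T)$.
\end{itemize}

\emph{Excess at most zero.} Here we prove bijectivity for all $n$ and $T$. For definite $B$ it follows from Proposition~\ref{definite} and \eqref{tree}. An indefinite algebra of excess $\leq0$ is ramified at some finite place, so it is of the form $B'$. We conclude by $(*)$, using induction on $n$ and then on $d_B$.

\emph{Positive excess.} For $n<g$ we use induction on $n$, then on the excess, and then descending induction on $d_B$. There are finitely many steps, and we increase $c$ by one at each.

If $d_B<g$, choose a ramified real place and an element of $T$. Then $(*)$ reduces us to an algebra $B'$ with the same excess and with $d_{B'}=d_B+1$.

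If $d_B=g$, choose an auxiliary prime not below $T$ above which $B$ splits and $K$ is hyperspecial. Resolve $j_{\emptyset!}k$ by the sheaves $k_{Z_J}$. By \S\ref{GO1} and \S\ref{GO2}, we get a spectral sequence
\[
E_1^{a,b}=\bigoplus_{|J|=a}\sH^b(B_J,T)
\]
whose abutment vanishes in degrees $<g$. For $b<2g$, the complex $\bigoplus_J\Omega_{B_J}^b$ is exact, since each $\omega_I$ contributes the augmented cochain complex of a non-empty simplex. By induction on $n$, the rows $b<n$ of the spectral sequence are these exact complexes. Hence $E_2^{0,n}=0$.

For $J\neq\emptyset$ the algebra $B_J$ has smaller excess, so $\sH^n(B_J,T)=\Omega_{B_J}^n$. Thus $\sH^n(B,T)$ injects into the kernel of $E_1^{1,n}\to E_1^{2,n}$, which is $\Omega_B^n$. This proves bijectivity.

\emph{Injectivity in degree $g$.} We use the same induction on the excess and on $d_B$. It suffices to note that $\Omega_B^g\to\Omega_{B'}^g$ is injective, and that so is $\Omega_B^g\to\bigoplus_\tau\Omega_{B_\tau}^g$ when $d_B=g$.
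\end{proof}

\begin{cor}\label{hilbert}
Let $\sH^n=\sH^n(M_2(F),\emptyset)$, with level $\SL_2(\cO_w)$ at all auxiliary places. Then $\Omega^n\to\sH^n$ is bijective for $n<g$ and injective for $n=g$.
\end{cor}

\begin{proof}
Let $\cR=\cR_{M_2(F)}$. By \eqref{tree}, the cone of $\cR^{G_w}\to\cR^{K_w}$ is $\cR^{I_w}/\cR^{K'_w}$. It lies in degrees $\geq g$ by Proposition~\ref{triv}. So $\sH^n(M_2(F),T)\to\sH^n$ is bijective for $n<g$ and injective for $n=g$. Now take $T$ large.
\end{proof}

\section{The \'etale model}

We describe the spaces $\cE(\Gamma)$ in terms of three-dimensional spheres. Let $\sS$ be the $\ell$-completion of $S^3$ and $\sE=B\sS$. All fibres and fibre products are homotopical.

\subsection{Recollections}\label{recall}

The space $\cE(R)$ is the relative $\ell$-adic function complex from $\operatorname{Spec}R$ to $B\SL_2$ over $\Z[1/\ell]$ \cite[\S2]{DF1}. We use three properties.
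\begin{enumerate}
\item[(E1)] There is a spectral sequence $H^s(R,\pi_t\sE)\Rightarrow\pi_{t-s}\cE(R)$ \cite{DF1}. Here $\pi_t\sE=\pi_{t-1}(S^3)\otimes\Z_\ell(2)$. Indeed, the Galois group acts on $\pi_4\sE$ by $\epsilon^2$, and a self-map of the group $\sS$ multiplies all homotopy groups by its degree.
\item[(E2)] The space $\cE(\cO/\n)=\prod_{v\mid\n}\cE(k_v)$ is simply connected, and the map $B\SL_2(\cO/\n)\to\cE(\cO/\n)$ is a mod $\ell$ homology equivalence \cite[Theorem 12.2]{Fri}. Its fibre is thus acyclic mod $\ell$, so the cohomology of $\cE(\Gamma)$ does not depend on the choice of $\n$.
\item[(E3)] The space $\cE(\cO[1/\ell])$ is simply connected, with $\pi_2=H^2(\cO[1/\ell],\Z_\ell(2))$. This group is $K_2(\cO)\otimes\Z_\ell$ by Tate's theorem, and the map to it from $H_2(\SL_2(\cO))$ is stabilisation \cite[\S8]{DF1}. Comparing long exact sequences gives $\pi_2\cE(\Gamma(\n))=\sK(\n)$.
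\end{enumerate}

\subsection{A presentation}

\begin{prop}\label{present}
Let $v_1,\dots,v_r$ be finite places prime to $\ell$. For some $s\geq r$ depending only on $F$, $\ell$ and $r$, the space $\cE(\cO[1/\ell])$ is the fibre of a map $h\colon\sS^s\to\sS^s$. Its map to $\cE(k_{v_i})$ is the $i$-th coordinate in the source of $h$, followed by the inclusion of the fibre $\sS$ of $\cE(k_{v_i})\to\sE$.
\end{prop}

\begin{proof}
Let $\Pi$ be the Galois group over $F$ of the maximal pro-$\ell$ extension of $F(\mu_\ell)$ unramified outside $\ell$. It is finitely generated, has $\ell$-cohomological dimension at most two, and computes the cohomology of $\cO[1/\ell]$ with coefficients in its finite $\ell$-primary modules \cite[Chapters VIII and X]{NSW}. Over $F(\mu_\ell)$ the fibration has unipotent monodromy on mod $\ell$ homotopy. So it descends to $B\Pi$, and $\cE(\cO[1/\ell])$ is its space of sections there.

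Choose a surjection onto $\Pi$ from the free profinite group $\tilde\Pi$ on $\sigma_0,\dots,\sigma_s$. We arrange that $\bar\epsilon(\sigma_0)^2\neq1$, and that $\sigma_i$ maps to the Frobenius at $v_i$ for $1\leq i\leq r$. By (E1), the space of sections over the circle $\sigma_0$ is contractible. The space of sections over $B\tilde\Pi$ is therefore $\sS^s$, with the stated maps to $\cE(k_{v_i})$.

Let $\mathsf R$ be the kernel of $\tilde\Pi\to\Pi$, and let $M$ be a finite abelian $\ell$-group. The relative cohomology of $(B\Pi,B\tilde\Pi)$ with coefficients in $M(2)$ is concentrated in degree two, where it equals $\Hom_\Pi(\mathsf R,M(2))$. This functor of $M$ is thus exact, so $(\mathsf R^{\mathrm{ab}}\otimes\Z_\ell(-2))_\Pi$ is free over $\Z_\ell$. Its rank is $s$, because the even module $k(2)$ has global Euler characteristic zero.

Attach two-cells to $B\tilde\Pi$ along $s$ elements of $\mathsf R$ which give a basis. The resulting profinite space maps to $B\Pi$, inducing an isomorphism on cohomology with all coefficients $M(2)$. By (E1) it has the same space of sections. Restriction to the boundaries of the cells defines $h$, and this space of sections is the fibre of $h$.
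\end{proof}

\subsubsection{}\label{level}
Suppose that $\bar\Gamma=\prod\bar\Gamma_i$ with $\bar\Gamma_i\subset\SL_2(k_{v_i})$, and let $X_i$ be the fibre of $B\bar\Gamma_i\to\sE$. By the proposition, $\cE(\Gamma)$ is the fibre of a map
\[
X_1\times\dots\times X_r\times\sS^{s-r}\longrightarrow\sS^s .
\]
If $\bar\Gamma_i=1$, then $X_i=\sS$, and it maps to the $i$-th factor of the source of $h$ with degree a unit multiple of $q_{v_i}^2-1$. So $\cE(\Gamma(\n))$, which depends only on the radical of $\n$, is the fibre of a self-map of $\sS^s$. On $\pi_3$ this map is a free resolution $P_1\to P_0$ of $\sK(\n)$.

\begin{lem}\label{koszul}
The $\ell$-adic chain complex of $\cE(\Gamma(\n))$ is quasi-isomorphic to the Koszul complex $\bigwedge P_1\otimes\Sym P_0$, with $P_1$ in degree $3$ and $P_0$ in degree $2$.
\end{lem}

\begin{proof}
After composing with a self-equivalence of $\sS^s$, we may assume that $P_1\to P_0$ is an integer matrix. The map is then the completion of a self-map of $(S^3_{(\ell)})^s$, so we may work over $\Z_{(\ell)}$.

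The chains on the loop space of $(S^3)^s$ and the cochains on $(S^3)^s$ are quasi-isomorphic, as differential graded algebras, to $\Sym P_0$ and $\bigwedge P_1^\vee$. The chains on the fibre are therefore a twisted tensor product of $\bigwedge P_1$ and $\Sym P_0$. The twisting element $t\in\bigwedge P_1^\vee\otimes\Sym P_0$ is determined up to gauge equivalence.

This algebra is graded commutative with zero differential, so gauge equivalent elements are equal. It is also torsion-free, so $t$ can be computed rationally. Rationally our map is a linear map of Eilenberg--MacLane spaces, and $t$ is its matrix.
\end{proof}

\subsection{Degrees one and two}

\begin{lem}\label{two}
For $\Gamma=\SL_2(\cO)$, the map in Theorem~\ref{A} is bijective in degrees $\leq1$ and injective in degree $2$.
\end{lem}

\begin{proof}
By \cite{Ser}, the congruence kernel is trivial and congruence subgroups have finite abelianisation. In particular $H^1(\Gamma,k)=0$.

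By (E3), an element of the source in degree two has the form $\xi+\sum a_\tau\omega_\tau$, where $\xi$ is a character of $K_2(\cO)$. Extend $\xi$ to a character $K_2(F)\to\Q_\ell/\Z_\ell$. We obtain a central extension of $\SL_2(F)$ by $\Q_\ell/\Z_\ell$. If it splits over $\Gamma$, then by \cite{Ser} it comes from a topological central extension of $\SL_2(\A_f)$. By \cite{Moo} it is then given by norm residue symbols at finite places.

These symbols vanish on $K_2(\cO)$, as $\mu_\ell\not\subset F_\fl$ for $\fl\mid\ell$. If $x\in F$ is negative only at $\tau$, the Steinberg symbol $c(-1,x)\in H_2(\SL_2(F))$ is $2$-torsion in $K_2(F)$. It pairs to $\pm1$ with $\omega_\tau$, and to zero with the other Euler classes. So all $a_\tau$ vanish, and then $\xi=0$.
\end{proof}

\section{The structure of the cohomology below the middle degree}

We can now prove the theorems of the introduction.

\subsection{Main result: statement and reduction}

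Choose cocycles on $\SL_2(\cO)$ representing the $\omega_I$. Let $\cZ(\Gamma)$ be the cone of the resulting map $C^*(\cE(\Gamma),k)\otimes\Omega\to C^*(\Gamma,k)$. Theorem~\ref{A} is equivalent to the following statement.

\begin{thm}\label{main}
For every congruence subgroup $\Gamma$ of level prime to $\ell$, we have $H^i(\cZ(\Gamma))=0$ for $i<g$.
\end{thm}

Granting this, the dual map of $\ell$-adic chain complexes is an isomorphism on homology in degrees $<g$. Theorem~\ref{B} then follows from Lemma~\ref{koszul}, taking a minimal resolution for the mod $\ell$ statement.

\begin{lem}\label{bottom}
Suppose that, for some $\Gamma$, the lowest non-zero cohomology of $\cZ(\Gamma)$ is in degree $i<g$. Then the same holds for all $\Gamma$, and all restriction maps between the groups $H^i(\cZ(\Gamma))$ are bijective.
\end{lem}

\begin{proof}
The group $\SL_2(\cO/\n)$ acts trivially on $H^*(\cE(\Gamma(\n)),k)$, because $\cE(\cO/\n)$ is simply connected. It acts trivially on $H^j(\Gamma(\n),k)$ for $j<g$, by Proposition~\ref{triv}. So it acts unipotently on $H^j(\cZ(\Gamma(\n)))$ for $j<g$. As it is generated by elements of order prime to $\ell$, this action is trivial. The lemma follows from the Hochschild--Serre spectral sequence, since any two of our groups contain a common $\Gamma(\n)$.
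\end{proof}

\subsection{The patched cohomology rings}

Let $\Lambda=\Z/\ell^n$, and let $\Gamma_N(m)\subset\SL_2(\cO)$ be the subgroup of level $\prod_{v\in Q_N}I_v(m)$. Put
\[
A(\Lambda)=\varinjlim_m\prod\nolimits_\cU H^*(\Gamma_N(m),\Lambda),\qquad
E(\Lambda)=\varinjlim_m\prod\nolimits_\cU H^*(\cE(\Gamma_N(m)),\Lambda).
\]
By Lemma~\ref{bottom}, it suffices to show that
\begin{equation}\label{compare}
E(k)\otimes\Omega\longrightarrow A(k)
\end{equation}
is bijective in degrees $<g$ and injective in degree $g$. By Lemmas~\ref{two} and~\ref{bottom}, it is injective in degree two.

The cohomology of $I_v(m)$ is that of a cyclic group, and its odd part dies as $m$ grows. In the limit it is the polynomial ring $\Lambda[e_v]$ on a class of degree two, with $w_ve_v=-e_v$ and $U_ve_v=e_v$. We view $e_v$ in both $E(\Lambda)$ and $A(\Lambda)$. The operators $w_v$ come from the finite group $\prod_v\SL_2(k_v)$, so they also act on $E(\Lambda)$, compatibly with \eqref{compare}.

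\begin{lem}\label{Ering}
The ring $E(\Lambda)[\emptyset]$ is a divided power algebra on $r$ generators of degree two, and $E(\Lambda)=E(\Lambda)[\emptyset]\otimes\bigotimes_v\Lambda[e_v]/(e_v^2)$. This is compatible with reduction modulo $\ell$.
\end{lem}

\begin{proof}
We use \S\ref{level}. The space $X_v$ is an $\sS$-fibration over $B\bar\Gamma_v$ with Euler class $c_2$, a unit multiple of $e_v^2$. In the limit its cohomology is $\Lambda[e_v]/(e_v^2)$. The Serre spectral sequence for $E(\Lambda)$ therefore starts from
\[
\bigotimes\nolimits_v\Lambda[e_v]/(e_v^2)\otimes H^*(\sS^{s-r},\Lambda)\otimes\mathsf D,
\]
where $\mathsf D$, the cohomology of the loop space of $\sS^s$, is a divided power algebra on $s$ generators. By comparison with the path fibration, $d_2=0$ and $d_3$ is the divided power derivation given by a map $\mathsf D^2\to H^3(\sS^{s-r},\Lambda)$.

This map is onto. Indeed, by Poitou--Tate duality, $\sK(\prod_{Q_N}v)/\ell$ is dual to the group of classes in $H^1(F,k(-1))$ unramified outside $Q_N$. This has dimension at most $r$ by Lemma~\ref{primes}. In its presentation from \S\ref{level}, the first $r$ columns are divisible by $\ell$, so the other $s-r$ are independent modulo $\ell$.

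The next page is thus $\bigotimes_v\Lambda[e_v]/(e_v^2)$ tensored with the divided power algebra on the kernel. It is concentrated in even degrees, so the spectral sequence degenerates. Each $w_v$ acts trivially on $\mathsf D$ and changes the sign of $e_v$. Hence restriction to the fibre identifies $E(\Lambda)[\emptyset]$ with that divided power algebra.
\end{proof}

\begin{lem}\label{Aring}
The ring $A=A(\Lambda)$ has the following properties.
\begin{enumerate}
\item For $v\notin J$, the map $e_v\colon A^{j-2}[J]\to A^j[J\cup v]$ is bijective for $j<g$ and injective for $j=g$.
\item If $\deg x<g$, then $U_v(xx')=U_v(x)U_v(x')$, and likewise for $U_v^{-1}$.
\item If $\deg x=2$, then $U_vx-x\in\Lambda e_v$.
\item Localising at $\m$ before taking the limit does not change $A^j$ for $j<g$, and preserves (1).
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cR$ be the complex with infinite level at $v$ and the given level elsewhere. By Proposition~\ref{triv}, $G_v$ acts trivially on its cohomology in degrees $<g$.

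For a trivial module $V$, the limit of $H^*(I_v(m),V)$ is $V[e_v]$, and $e_v$ maps its $+$ eigenspace isomorphically onto its $-$ eigenspace. Filtering $\cR$ by truncations proves (1).

The operator $U_v$ is, up to the factor $q_v^{-1}=1$, conjugation followed by corestriction from a subgroup of index $q_v^2$. Restriction to this subgroup is bijective in degrees $<g$. The projection formula then gives (2).

The class $U_vx-x$ vanishes at infinite level at $v$. By Hochschild--Serre, such classes of degree two are multiples of $e_v$ in the limit. This is (3).

For (4), note that $T_x$ acts by its degree on $H^*(\SL_2(\cO_x),V)$ when $V$ is trivial, and apply Proposition~\ref{triv} at $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\subsubsection{Step 1: degree two}

By the definition of $\sH^*$, there is a spectral sequence
\begin{equation}\label{ss}
E_1^{a,j}=\bigoplus_{|J|=a}A^j(k)_\m[J]\ \Longrightarrow\ \sH^{a+j},
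\end{equation}
with $d_1$ given by the $z_v$. Its abutment is described by Corollary~\ref{hilbert}. By Lemma~\ref{Aring}, for $j<g$ the summand indexed by $J$ is $\prod_{v\in J}e_v\cdot A^{j-2a}(k)[\emptyset]$. It follows that $A^1(k)=0$, and that the common kernel of the $z_v$ on $A^2(k)[\emptyset]$ is $\Omega^2$.

Fix $n$ such that $\ell^n\nmid g!$. Since \eqref{compare} is injective in degree two, the $z_v$ are jointly injective on the $r$-dimensional space $E^2(k)[\emptyset]$. So $E^2(\Lambda)[\emptyset]$ has a basis $(\xi_v)$ such that, in $A(\Lambda)$, we have $z_v\xi_v=e_v$ and $z_v\xi_{v'}=0$ for $v'\neq v$.

By Lemma~\ref{Aring}(3), $U_v^{\pm1}$ sends $\xi_v$ to $\xi_v\pm e_v/2$ and fixes the other $\xi_{v'}$. It also fixes the $\omega_\tau$. As $e_v^2=0$, Lemma~\ref{Aring}(2) gives
\begin{equation}\label{deriv}
z_v(\xi^\alpha\omega_I)=\alpha_v\,e_v\,\xi^{\alpha-1_v}\omega_I
\end{equation}
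for every multi-index $\alpha$. Let $\xi^{[\alpha]}\in E(\Lambda)[\emptyset]$ be the divided powers, so that $\alpha!\,\xi^{[\alpha]}=\xi^\alpha$. We put $\xi^{[\alpha]}=0$ if $\alpha$ has a negative entry.

\subsubsection{Step 2: induction on the degree}

We prove the following for the classes $\xi^{[\alpha]}\omega_I$ of degree $j\leq g$ in $A^j(k)[\emptyset]$.
\begin{enumerate}
\item[(a)] They satisfy $z_v(\xi^{[\alpha]}\omega_I)=e_v\,\xi^{[\alpha-1_v]}\omega_I$.
\item[(b)] They are linearly independent.
\item[(c)] If $j<g$, they span $A^j(k)[\emptyset]$.
\end{enumerate}
Assume these statements in degrees below $j$.

For (a) we may take $j$ even. Then $A^{j-1}(k)=0$, by (c) and Lemma~\ref{Aring}(1). So $A^{j-1}(\Z/\ell^{n-1})=0$, and the map $A^j(k)\to A^j(\Lambda)$ induced by multiplication by $\ell^{n-1}$ is injective. By \eqref{deriv}, the difference of the two sides of (a) in $A^j(\Lambda)$ is killed by $\alpha!$, hence by $\ell^{n-1}$. Its reduction modulo $\ell$ is therefore zero.

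By induction, the rows below $j$ of \eqref{ss} form the de Rham complex of a divided power algebra, tensored with $\Omega$. This complex is exact in positive degrees. So $\sH^j$ is the common kernel of the $z_v$ on $A^j(k)_\m[\emptyset]$. By Corollary~\ref{hilbert}, $\Omega^j$ injects into this kernel, and equals it if $j<g$.

Given a linear relation among our classes, apply each $z_v$. By (a), Lemma~\ref{Aring}(1) and induction, only terms with $\alpha=0$ occur. These are independent, as we have just seen. This proves (b).

Let $j<g$ and $x\in A^j(k)[\emptyset]$. The family $(z_vx)_v$ is a closed one-form in the divided power de Rham complex. So it equals $(z_vx')_v$ for some combination $x'$ of our classes. Then $x-x'\in\Omega^j$, which proves (c).

\subsubsection{Step 3: conclusion}

By (b) and (c), on the summands $[\emptyset]$ the map \eqref{compare} is bijective in degrees $<g$ and injective in degree $g$. Multiplying by the $e_v$ and using Lemmas~\ref{Ering} and~\ref{Aring}(1) gives the same on every summand $[J]$. This proves Theorem~\ref{main}, and with it Theorems~\ref{A} and~\ref{B}. \qed

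\end{document}
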